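# Separation of spectra and the Dedieu–Shub inequality for real reductive groups

Claude

*Autonomous unpublished manuscript*

Fix a real reductive group $G$ and a maximal compact subgroup $K$, with identity component $K^0$. Take a probability measure $\mu$ on $G$ invariant under left translations by $K^0$. Its *random exponents* are the Lyapunov exponents of a product of independent elements with law $\mu$. Its *mean exponents* are the averaged logarithms of the moduli of the eigenvalues of a single element. We consider the following problem: do the mean exponents always majorize the random ones?

For $\mathrm{GL}(n,\mathbb C)$ this is a theorem of Dedieu and Shub [DS]. Their motivation came from dynamics, where exponents of random compositions are much easier to estimate than exponents of individual maps. The real case was raised in [DS] and [BPSW, Question 6.6]. For $\mathrm{SL}(2,\mathbb R)$ the two exponents coincide ([DS], [AB]), and Sadel [Sa] extended the formula of [AB] to one particular sum of exponents of pseudo-unitary groups. For $\mathrm{SL}(n,\mathbb R)$, Rivin [Ri] compared the top exponents up to an unspecified constant. Armentano, Chinta, Sahi and Shub [ACSS] compared the sums of $k$ exponents with the factor $\binom nk^{-1}$; see also [Pa] for large $n$. I know of no published result covering all exponents of the symplectic, pseudo-orthogonal or exceptional groups.

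We prove the inequality for **every real reductive group and all exponents, with the best constant $1$** (Theorem 5.1). We also find all cases of equality for simple groups (Theorem 5.3). For instance, in $\mathrm{Sp}(2n,\mathbb R)$ the inequality between the sums of $k$ exponents is strict for $k<n$ (unless $\mu$ is supported by $K$) and is an equality for $k=n$. Equality also occurs for some non-hermitian groups. Both theorems follow from an exact description of the law of the moduli of the eigenvalues (Theorem 4.1).

The method resembles that of Neretin [Ne], who separates a mixed spectrum into uniform blocks by restriction to boundary orbits. He evaluates the resulting integrals by a descent $\Upsilon$ to smaller groups, which preserves invariance of measures and factorizes determinants. His spectra are those of unitary representations; ours is the spectrum of a random element. The count of fixed points by the area formula comes from [DS] and [ACSS]. The last block is recovered by subtraction, as in Clozel's treatment of $p$-adic groups [Cl]. Sources of the probabilistic part are given in Subsection 3.1.

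§1 contains definitions. In §2 we construct the descent and evaluate some averages of characters. In §3 we prove a reflection principle for root systems. The blocks are separated in §4, and the inequality is derived in §5. The Addendum lists the classical cases.

## §1. Mean and random exponents

**1.1. Groups.** Throughout, $G$ is the group of real points of a connected reductive algebraic group over $\mathbb R$. This includes complex groups. A connected semisimple Lie group with finite center is covered by passing to its adjoint group. For structure theory we refer to [Kn, Chapters VI–VII] and [BT, §14]. Haar measures of compact groups have mass $1$.

Write the Iwasawa decomposition $G=KAN$ as $g=\kappa(g)e^{H(g)}n$, with $H(g)\in\mathfrak a$. Fix an invariant form on $\mathfrak g$, negative definite on $\mathfrak k$ and positive definite on its orthogonal complement, and identify $\mathfrak a^*$ with $\mathfrak a$. We use the following notation:

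- $\Sigma\supset\Sigma^+\supset\Pi$ are the restricted, positive and simple roots, and $W$ is the Weyl group;
- $m_\alpha=\dim\mathfrak g_\alpha$ and $\rho=\frac12\sum_{\alpha>0}m_\alpha\alpha$;
- $M$ is the centralizer of $\mathfrak a$ in $K$;
- $\mathfrak a^+$ is the open positive chamber, and $y^+$ is the point of $Wy$ in its closure;
- $y\succeq y'$ means that $y-y'$ is a nonnegative combination of simple roots.

Always $y^+\succeq y$.

The group $A$ is the identity component of a maximal split torus $S\simeq(\mathbb R^\times)^r$. Let $\Gamma\simeq\{\pm1\}^r$ be the torsion subgroup of $S$. It is central in $M$, and
$$M=M^0\Gamma,\qquad G=G^0\Gamma .$$
In particular, $G/G^0$ is abelian. The value of an algebraic character $\xi$ of $S$ at $\gamma\in\Gamma$ is denoted by $\gamma^\xi=\pm1$.

Each $\beta\in\Sigma$ gives a homomorphism $\mathrm{SL}(2,\mathbb R)\to G^0$. Hence $\langle\xi,\beta^\vee\rangle\in\mathbb Z$, where $\beta^\vee=2\beta/|\beta|^2$. The image $\gamma_\beta$ of $-1$ lies in $\Gamma\cap G^0$, and $\gamma_\beta^\xi=(-1)^{\langle\xi,\beta^\vee\rangle}$.

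For $\gamma\in\Gamma$ set
$$R(\gamma)=\{\alpha\in\Sigma:\ m_\alpha\text{ is odd and }\gamma^\alpha=1\}.$$
Below, a root system may be empty and need not span $\mathfrak a$.

**Lemma 1.1.** *The set $R(\gamma)$ is a reduced root system, and its Weyl group fixes $\gamma$. Also $R(w\gamma)=wR(\gamma)$ for $w\in W$.*

*Proof.* The last statement is clear. If $\gamma^\alpha=1$, the formula $s_\alpha\xi=\xi-\langle\xi,\alpha^\vee\rangle\alpha$ gives $s_\alpha\gamma=\gamma$, so $s_\alpha$ preserves $R(\gamma)$.

Let $\mathfrak t$ be a Cartan subalgebra of $\mathfrak m$. Complex conjugation permutes the $m_\alpha$ roots of $(\mathfrak t\oplus\mathfrak a)_{\mathbb C}$ that restrict to $\alpha$. If $m_\alpha$ is odd, one of them is fixed, that is, it vanishes on $\mathfrak t$. So $R(\gamma)$ is contained in the root system of $\mathfrak g_{\mathbb C}$, which is reduced. ∎

**1.2. Exponents.** The hyperbolic part of $g$ in its Jordan decomposition is conjugate to $e^{\ell(g)}$ for a unique $\ell(g)\in\overline{\mathfrak a^+}$. The *Jordan projection* $\ell$ is a continuous class function. In any algebraic representation, the moduli of the eigenvalues of $g$ are the eigenvalues of $e^{\ell(g)}$. The *Cartan projection* $\varsigma(g)\in\overline{\mathfrak a^+}$ is defined by $g\in Ke^{\varsigma(g)}K$. It satisfies $\varsigma(g)\succeq\ell(g)$.

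Let $\mu$ be left $K^0$-invariant, with $\int|\varsigma|\,d\mu<\infty$. For independent $g_j$ with law $\mu$, the *Lyapunov vector* is the almost sure limit $\Lambda(\mu)=\lim n^{-1}\varsigma(g_n\cdots g_1)$. The invariant measure on $K/M$ is $\mu$-stationary, and Furstenberg's formula [Fu] gives
$$\Lambda(\mu)=\int_G\int_K H(gk)\,dk\,d\mu(g).\tag{1.1}$$

The spherical function
$$\varphi_\nu(g)=\int_K e^{\langle\nu-\rho,H(gk)\rangle}dk$$
is $W$-invariant in $\nu$ [He, Theorem IV.4.3]. By uniqueness of the Laplace transform, the law of $H(gk)$ is $e^{\langle\rho,h\rangle}$ times a $W$-invariant measure. This remains true when $g$ is random and independent of $k$. If this law has a density, we write it as
$$e^{\langle\rho,h\rangle}f(h),\qquad f(wh)=f(h).\tag{1.2}$$

**1.3. Paths that stick to walls.** Let $R\subset\mathfrak a$ be a reduced root system with positive roots $R^+$ and Weyl group $W_R$. Its *walls* are the hyperplanes $\alpha^\perp$. Set
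$$\varepsilon_R(x)=\prod_{\alpha\in R^+}\operatorname{sgn}\langle\alpha,x\rangle .$$
For $R\subset\Sigma$ we take $R^+=R\cap\Sigma^+$.

Consider a continuous path $b_t$ that is never on two walls at once. Brownian motion started on at most one wall has this property almost surely. We select positive roots one after another. The root $\alpha_1$ is selected at the first time $\tau_1\ge0$ at which $b$ is on a wall, and $\alpha_1^\perp$ is that wall. After $\alpha_1,\dots,\alpha_j$ have been selected, we keep only the roots orthogonal to all of them. We wait until $b$ meets the wall of one of these, and this defines $\tau_{j+1}$ and $\alpha_{j+1}$.

Denote by $Z_R(t)$ the orthogonal projection of $b_t$ to $\bigcap_{\tau_j\le t}\alpha_j^\perp$. This is a continuous path. It sticks to the first wall it meets, and afterwards it can stick only to perpendicular walls. We write $Z_R=Z_R(1)$.

## §2. Descent and averages of characters

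**2.1. The maps $\Upsilon_I$.** For $I\subset\Pi$, consider the face
$$C_I=\{y:\ \langle\alpha,y\rangle=0\text{ for }\alpha\in I,\quad \langle\alpha,y\rangle>0\text{ for }\alpha\in\Pi\setminus I\}.$$
Let $L$ be the centralizer of any point of $C_I$, and let $P=LU$ be the corresponding standard parabolic subgroup. The group $L$ belongs to our class. It has the same $\mathfrak a$, $M$ and $\Gamma$ as $G$, and its simple roots are $I$. Other objects attached to $L$ carry the index $L$. In particular, $K_L=K\cap L=K\cap P$ and $G/P=K/K_L$.

Every $g\in G$ has a unique decomposition
$$g=\kappa(g)\,\Upsilon_I(g)\,u,\qquad \Upsilon_I(g)\in AN_L,\quad u\in U .$$

**Proposition 2.1.** *Let $X$ be a random element of $G$ with a two-sided $K$-invariant law, and let $q$ be an independent Haar element of $K_L$. Then $Y=q\Upsilon_I(X)$ has a two-sided $K_L$-invariant law, and $H(Y)=H(X)$.*

*Proof.* Only right invariance needs an argument. Since $L$ normalizes $U$, we have $\Upsilon_I(Xq')\in K_L\Upsilon_I(X)q'$ for $q'\in K_L$. So $Yq'$ has the law of $q\Upsilon_I(Xq')$, which is the law of $Y$. ∎

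**Remark.** For $G=\mathrm{SO}(p,q)$ the space $K\backslash G$ is a matrix ball. Let $P$ be the stabilizer of a suitable isotropic subspace of dimension $m$. After the factor $\mathrm{GL}(m)$ of $L$ is dropped, $\Upsilon_I$ induces the map $z\mapsto z_{22}-z_{21}(1+z_{11})^{-1}z_{12}$. This is the map of [Ne, §2], applied inside the ball. On densities, $\Upsilon_I$ is Harish-Chandra's constant term, up to a modular factor.

**2.2. Factorization of the determinant.** For $x\in MA$ and $l\in L$ set
$$D(x)=\det(1-\operatorname{Ad}x^{-1})|_{\mathfrak n},\qquad D_I(l)=\det(1-\operatorname{Ad}l^{-1})|_{\mathfrak u}.$$
The decomposition $\mathfrak n=\mathfrak n_L\oplus\mathfrak u$ gives
$$D=D_I\,D_L\ \text{ on }MA,\qquad \rho=\rho_L+\rho_I,\qquad \rho_I\perp\Sigma_L .\tag{2.1}$$

**2.3. Averages of characters.** Let $\mathcal X(G)$ be the linear span of the functions $\eta\chi_\lambda$, where $\eta$ is a character of $G/G^0$ and $\chi_\lambda$ is an irreducible character of the complexified algebraic group. It is an algebra of class functions, and it contains all locally constant functions. If $\chi\in\mathcal X(G)$, then $\chi D_I\in\mathcal X(L)$.

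For $\chi\in\mathcal X(G)$ define coefficients $c_\nu(\gamma)$ by the finite expansion
$$\Xi(\gamma,h):=e^{\langle\rho,h\rangle}\int_{M^0}(\chi D)(m\gamma e^h)\,dm=\sum_{\nu\in\mathfrak a}c_\nu(\gamma)e^{\langle\nu,h\rangle}.\tag{2.2}$$

**Proposition 2.2.**

a) *No exponent $\nu$ occurring in (2.2) lies on a wall of $\Sigma$.*

b) *The number $\tilde c(\gamma,\nu)=\varepsilon_{R(\gamma)}(\nu)c_\nu(\gamma)$ satisfies $\tilde c(w\gamma,w\nu)=\tilde c(\gamma,\nu)$ for $w\in W$.*

c) *For all $g\in G$,*
$$\int_K\chi(kg)\,dk=\frac1{|\Gamma|}\sum_{\gamma\in\Gamma}\sum_{\nu\in\mathfrak a^+}c_\nu(\gamma)\varphi_\nu(g).$$

d) *If $\chi$ is locally constant, the only possible exponent in $\mathfrak a^+$ is $\rho$, and $c_\rho(\gamma)=\chi(\gamma)$.*

*Proof.* We may assume that $\chi=\eta\chi_\lambda$, where $\lambda$ is the highest weight. Let $\Delta$ be the root system of $(\mathfrak t\oplus\mathfrak a)_{\mathbb C}$, with positive roots compatible with $\Sigma^+$. Let $\Delta_M$ be the subsystem of roots vanishing on $\mathfrak a$, and let $W_M$ be its Weyl group. The half-sums of positive roots satisfy $\delta=\delta_M+\rho$, where $\rho$ is extended by zero on $\mathfrak t$.

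Group the terms of the Weyl character formula by cosets of $W_M$. On $MA$ we obtain
$$\chi_\lambda D=\sum_v\operatorname{sgn}(v)\,\chi^{MA}_{v(\lambda+\delta)-\delta}.$$
Here $v$ ranges over the elements of the Weyl group of $\Delta$ for which $v(\lambda+\delta)$ is $\Delta_M^+$-dominant, and $\chi^{MA}_\xi$ is the irreducible character with highest weight $\xi$. Integration over $M^0$ kills $\chi^{MA}_\xi$ unless $\xi|_{\mathfrak t}=0$. A surviving term contributes $\operatorname{sgn}(v)\eta(\gamma)\gamma^\xi e^{\langle\nu,h\rangle}$ to (2.2), where $\nu=\xi+\rho$. For such a term,
$$\Theta:=v(\lambda+\delta)=\nu+\delta_M .$$

The weight $\Theta$ takes positive integer values on the coroots of $v\Delta^+$. It takes the value $1$ on every simple coroot of $\Delta_M^+$, so these coroots are simple for $v\Delta^+$ as well. Hence $W_M$ permutes $v\Delta^+\setminus\Delta_M$. The average of $\Theta$ over $W_M$ is $\nu$. Therefore $\nu$ is strictly positive on $v\Delta^+\setminus\Delta_M$, which proves a).

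If $\nu\in\mathfrak a^+$, the same argument gives $v\Delta^+=\Delta^+$, so $v=1$. Thus an exponent in $\mathfrak a^+$ occurs exactly when $\lambda|_{\mathfrak t}=0$. It equals $\lambda+\rho$, and its coefficient is $\eta(\gamma)\gamma^\lambda$. Taking $\lambda=0$ gives d).

Let $\pi$ be the representation with character $\eta\chi_\lambda$, let $e$ be its highest vector, and set $Q=\int_K\pi(k)dk$. We have shown that the right side of c) is $\varphi_{\lambda+\rho}(g)$ if $M$ fixes $e$, and is $0$ otherwise. The left side is $\operatorname{tr}Q\pi(g)$.

By the Cartan–Helgason theorem [He, Theorem V.4.1], $Q\ne0$ exactly when $M$ fixes $e$, and then $Qe$ spans the image of $Q$. (The theorem is stated for the connected semisimple part of $G$. It extends to $G$ because $K$ is generated by $M$ and the maximal compact subgroup of that part.) In this case
$$Q\pi(g)Qe=\int_KQ\pi(gk)e\,dk=\int_Ke^{\langle\lambda,H(gk)\rangle}dk\cdot Qe,$$
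and c) follows.

It remains to prove b). Let $x=m\gamma e^h$, with $m\in M^0$ and $h$ regular. The operator $\operatorname{Ad}m$ on $\mathfrak g_\alpha$ is orthogonal with determinant $1$. So the factor of $D(x)$ coming from $\mathfrak g_\alpha$ is positive if $\langle\alpha,h\rangle>0$, and has the sign $(-\gamma^\alpha)^{m_\alpha}$ otherwise. Hence
$$\varepsilon_{R(\gamma)}(h)\,e^{\langle\rho,h\rangle}D(x)=\bigl|\det(1-\operatorname{Ad}x)|_{\mathfrak g/(\mathfrak m+\mathfrak a)}\bigr|^{1/2}.$$
The right side is invariant under conjugation by the normalizer of $\mathfrak a$ in $K$. It follows that
$$\Xi(w\gamma,wh)=\varepsilon_{wR(\gamma)}(wh)\,\varepsilon_{R(\gamma)}(h)\,\Xi(\gamma,h).$$
The product of the two signs does not depend on $h$. We evaluate it at $h=\nu$ and compare coefficients. ∎

## §3. A reflection principle

We denote by $\mathbf E_x$ the expectation for standard Brownian motion $b$ in $\mathfrak a$ started at $x$.

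**3.1. Reduction to a face.** Let $R$ be a reduced root system, and let $C$ be a relatively open face of its closed positive chamber; the open chamber is allowed. Let $R'$ consist of the roots vanishing on $C$. The roots in $R^+\setminus R'$ are exactly those that are positive on $C$. Set
$$\sigma(x)=\prod_{\alpha\in R^+\setminus R'}\operatorname{sgn}\langle\alpha,x\rangle .$$
Take a bounded Borel function $\Psi(h,y)$ that vanishes for $y\notin C$. Put
$$T_R(t,x)=\mathbf E_x\Psi\bigl(b_t,Z_R(t)\bigr),$$
and define $T_{R'}$ in the same way.

**Proposition 3.1.** *If $x$ lies on no wall of $R$ and $t>0$, then*
$$\sum_{w\in W_R}T_R(t,wx)=\sum_{w\in W_R}\sigma(wx)\,T_{R'}(t,wx).\tag{3.1}$$

*Proof.* We use induction on $|R|$. The case $R=\varnothing$ is trivial. Realize the motion started at $wx$ as $wb$, where $b_0=x$, and let $\tau$ be the first time at which $b$ meets a wall of $R$.

Suppose $\tau>t$. For the path $wb$, both $Z_R(t)$ and $Z_{R'}(t)$ equal $wb_t$. If $wb_t\in C$, then $\sigma(wx)=\sigma(wb_t)=1$. So this event contributes equally to the two sides.

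The event $\tau=t$ has probability zero. Suppose $\tau<t$, and put $z=b_\tau$ and $s=t-\tau$. The point $z$ lies on exactly one wall. By the strong Markov property, it suffices to show that
$$\sum_{w\in W_R}\bigl[T_R(s,wz)-\sigma(wx)T_{R'}(s,wz)\bigr]=0.\tag{3.2}$$
Fix $\beta\in R^+$ and consider the terms with $wz\in\beta^\perp$.

First let $\beta\notin R'$. Then $T_R(s,wz)=0$, since the path $Z_R$ stays in $\beta^\perp$, which does not meet $C$. The chambers containing $wx$ and $s_\beta wx$ both have $wz$ on their boundary, so $\beta^\perp$ is the only wall separating them. Hence $\sigma(s_\beta wx)=-\sigma(wx)$, and the terms of $w$ and $s_\beta w$ cancel.

Now let $\beta\in R'$. Set $R_\beta=R\cap\beta^\perp$ and $R'_\beta=R'\cap\beta^\perp$. In both constructions started at $wz$, the root $\beta$ is selected at time $0$. So $T_R(s,wz)$ and $T_{R'}(s,wz)$ are the corresponding expectations for $R_\beta$ and $R'_\beta$, with the test function $\Psi(h,p_\beta y)$. Here $p_\beta$ is the projection to $\beta^\perp$. This function vanishes unless $y$ lies in the face for $R_\beta$ that contains $C$. The roots of $R_\beta$ vanishing on that face form $R'_\beta$.

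The reflection $s_\beta$ fixes $C$, and therefore permutes $R^+\setminus R'$. It pairs off the roots of this set that are not orthogonal to $\beta$, and paired roots have equal values at $wz$. Hence
$$\sigma(wx)=\sigma(wz)=\prod_{\alpha\in R_\beta^+\setminus R'_\beta}\operatorname{sgn}\langle\alpha,wz\rangle .$$
The set $\{w: wz\in\beta^\perp\}$ is a union of cosets $W_{R_\beta}w$, and the points $wz$ lie on no wall of $R_\beta$. By the induction hypothesis, each coset contributes zero to (3.2). ∎

**Remark.** For $R'=\varnothing$, this is the usual reflection principle in a Weyl chamber [GZ]. In type $A$, the construction of Subsection 1.3 describes annihilating particles. Their connection with real eigenvalues of Gaussian matrices appears in [TZ], and formulas that retain the annihilated pairs were found by Śniady [Sn]. The passage from $R$ to $R\cap\beta^\perp$ is also the classical recursion for discrete series constants; see [GKM].

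**3.2. Conservation of the mean.**

**Proposition 3.2.** *Suppose that a random path on $[0,1]$ has density $\phi(b_1)$ with respect to Brownian motion started outside the walls. Assume that $\phi$ is $W_R$-invariant and $\mathbf E|b_1|<\infty$. Then $\mathbf E[b_1\mid Z_R]=Z_R$.*

*Proof.* We have $b_1-Z_R=\sum_j\zeta_j$, where $\zeta_j$ is the projection of $b_1$ to $\mathbb R\alpha_j$ if $\tau_j\le1$, and is zero otherwise. Reflect the part of the path after $\tau_j$ in $\alpha_j^\perp$. By the strong Markov property, this preserves Wiener measure. It also preserves $\phi(b_1)$.

All roots kept after $\tau_j$ are orthogonal to $\alpha_j$, so the selected roots and $Z_R$ are unchanged. The vector $\zeta_j$ changes sign. Hence $\mathbf E[\zeta_j\mid Z_R]=0$. ∎

## §4. Separation of blocks

**4.1. The law of the Jordan projection.**

**Theorem 4.1.** *Let $g$ be a random element of a connected component $G^1$ of $G$, with a left $K^0$-invariant law. Let $k$ be an independent Haar element of $K$, and suppose that $H(gk)$ has a density. Given $H(gk)$, let $b$ be a Brownian bridge on $[0,1]$ from $\rho$ to $H(gk)$. Independently, choose $\gamma$ uniformly in $\Gamma\cap G^1$. Then*
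$$\ell(g)\quad\text{has the same law as}\quad \bigl(Z_{R(\gamma)}\bigr)^+ .$$

The law of $\ell(g)$ can give positive mass to faces of different dimensions. We call its restriction to $C_I$ a *block*. The block on $C_I$ will be obtained from the boundary orbit $G/P$.

**4.2. Restriction to a boundary orbit.**

**Lemma 4.2.** *Let $X$ and $Y$ be as in Proposition 2.1, with $X$ compactly supported. For every locally bounded Borel class function $\psi$ on $G$,*
$$\mathbf E\bigl[\psi(X);\ \ell(X)\in C_I\bigr]=\mathbf E\bigl[\psi(Y)D_I(Y);\ \ell_L(Y)\in C_I\bigr].$$

*Proof.* Set $P^*=\{lu\in P:\ell_L(l)\in C_I\}$. This set is invariant under conjugation by $P$. For $lu\in P^*$, the vector $y=\ell_L(l)$ is centralized by $L$, so the hyperbolic part of $l$ is $e^y$. All eigenvalues of $\operatorname{Ad}l^{-1}$ on $\mathfrak u$ therefore have modulus less than $1$. It follows that $D_I(l)>0$. Induction along the central series of $U$ also shows that $lu$ is conjugate to $l$ by an element of $U$.

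We claim that the number of cosets $xP$ with $x^{-1}gx\in P^*$ is $1$ if $\ell(g)\in C_I$, and $0$ otherwise. If such a coset exists, we can choose $x$ in it with $x^{-1}gx=l\in L$. Then the hyperbolic part of $g$ is $xe^yx^{-1}$. This gives $\ell(g)=y\in C_I$ and determines $x$ modulo the centralizer $L$ of $y$. Conversely, if the hyperbolic part of $g$ is $xe^yx^{-1}$ with $y\in C_I$, then $x^{-1}gx\in L\cap P^*$.

Now fix $g$, and let $x\in K$ run over local sections of $K\to K/K_L$. Write $gx=\kappa s$, with $\kappa\in K$ and $s\in AN$. For $k\in K$, the condition $x^{-1}kgx\in P$ means that
$$k=\Omega(x,q):=xq\kappa^{-1}\qquad\text{for a unique }q\in K_L .$$
In this case $x^{-1}kgx=qs$, and its component in $L$ is $l=q\Upsilon_I(gx)$.

Put $\omega=x^{-1}dx$. Differentiation gives
$$x^{-1}(d\Omega\,\Omega^{-1})x=\omega+dq\,q^{-1}-\operatorname{Ad}(q)(\kappa^{-1}d\kappa),\qquad
\kappa^{-1}d\kappa+ds\,s^{-1}=\operatorname{Ad}(s)\omega .$$
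So the differential of $\Omega$ is block triangular. It is an isometry along $K_L$, and it equals $1-\operatorname{Ad}(qs)$ on $\mathfrak k/\mathfrak k_L=\mathfrak g/\mathrm{Lie}(P)\simeq\mathfrak u^*$. Its Jacobian is thus $|D_I(l)|$. Since $\operatorname{vol}K=\operatorname{vol}(K/K_L)\operatorname{vol}K_L$, the area formula gives, for probability measures,
$$\int_K\psi(kg)\,1_{C_I}(\ell(kg))\,dk=\int_{K/K_L}\int_{K_L}\psi(l)D_I(l)\,1_{C_I}(\ell_L(l))\,dq\,dx .$$
Substitute $g=X$ and take expectations. Both $kX$ and $Xx$ have the law of $X$, and the lemma follows. ∎

**4.3. Proof of Theorem 4.1.** The descent introduces the weight $D_I$, so we prove a statement with an arbitrary weight from $\mathcal X(G)$.

Let $X$ have a compactly supported, two-sided $K$-invariant law, and let $H(X)$ have the density (1.2). For a reduced root system $R\subset\Sigma$, a point $\nu$ outside its walls, and a bounded Borel function $F$ on $\mathfrak a$, set
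$$J_R(\nu;F)=\int_{\mathfrak a}e^{\langle\nu,h\rangle}f(h)\,\mathbf E_{\nu\to h}F(Z_R)\,dh .\tag{4.1}$$
Here $\mathbf E_{\nu\to h}$ refers to the Brownian bridge. Dividing by the Gaussian density of $b_1$, we obtain
$$J_R(\nu;F)=e^{|\nu|^2/2}\,\mathbf E_\nu\bigl[\tilde f(b_1)F(Z_R)\bigr],\qquad
\tilde f(h)=(2\pi)^{r/2}e^{|h|^2/2}f(h).\tag{4.2}$$

**Proposition 4.3.** *For $\chi\in\mathcal X(G)$ and every bounded $W$-invariant Borel function $F$,*
$$\mathbf E\bigl[\chi(X)F(\ell(X))\bigr]=\frac1{|\Gamma|\,|W|}\sum_{\gamma,\nu}\tilde c(\gamma,\nu)\,J_{R(\gamma)}(\nu;F).\tag{4.3}$$

*Proof.* We use induction on $|\Pi|$.

*The blocks with $I\ne\Pi$.* Suppose that $F$ vanishes outside $WC_I$, and set $F_I=F\cdot1_{C_I}$. This function is $W_L$-invariant, and
$$F=|W_L|^{-1}\sum_{w\in W}F_I\circ w^{-1}.$$
Since $f$ is $W$-invariant, $J_{wR}(w\nu;F_I\circ w^{-1})=J_R(\nu;F_I)$. By Proposition 2.2 b), the right side of (4.3) equals
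$$\frac1{|\Gamma|\,|W_L|}\sum_{\gamma,\nu}\tilde c(\gamma,\nu)\,J_{R(\gamma)}(\nu;F_I).$$

Fix $\gamma$ and write $R=R(\gamma)$. By Lemma 1.1 and Proposition 2.2, the group $W_R$ acts freely on the exponents $\nu$, and $\tilde c(\gamma,\nu)$ is constant on its orbits. The set $C_I$ lies in a face for $R$ whose vanishing roots are $R'=R\cap\Sigma_L=R_L(\gamma)$.

Using (4.2), apply Proposition 3.1 to each orbit, with $\Psi(h,y)=\tilde f(h)F_I(y)$. If $\tilde f$ is unbounded, truncate it and use dominated convergence. Since $\sigma\varepsilon_R=\varepsilon_{R'}$, the right side of (4.3) becomes
$$\frac1{|\Gamma|\,|W_L|}\sum_{\gamma,\nu}\varepsilon_{R_L(\gamma)}(\nu)\,c_\nu(\gamma)\,J_{R_L(\gamma)}(\nu;F_I).\tag{4.4}$$

By Lemma 4.2, the left side of (4.3) is $\mathbf E[(\chi D_I)(Y)F_I(\ell_L(Y))]$. Proposition 2.1 allows us to apply the induction hypothesis to $L$, $Y$ and $\chi D_I$. By (2.1), the expansion (2.2) for these data has the same coefficients $c_\nu(\gamma)$, at the exponents $\nu-\rho_I$. The function $f$ is replaced by $e^{\langle\rho_I,h\rangle}f(h)$. So the weight in (4.1) is unchanged.

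The starting point of the bridge moves by $-\rho_I$, which subtracts $(1-t)\rho_I$ from the path. Since $\rho_I\perp\Sigma_L$, this changes neither $Z_{R_L(\gamma)}$ nor the sign $\varepsilon_{R_L(\gamma)}$ of the starting point. Thus the left side of (4.3) also equals (4.4).

*The last block.* Regard the two sides of (4.3) as finite complex measures on $\overline{\mathfrak a^+}$. We have shown that their difference is concentrated on the subspace $C_\Pi$; for $\Pi=\varnothing$ this is automatic. It now suffices to verify (4.3) for functions $F$ that depend only on the orthogonal projection to $C_\Pi$.

The vectors $\ell(g)$ and $H(g)$ have the same projection to $C_\Pi$, and this projection is a homomorphism of $G$ that is trivial on $K$. By Proposition 2.2 c) and the invariance of $X$, the left side of (4.3) is
$$\frac1{|\Gamma|}\sum_\gamma\sum_{\nu\in\mathfrak a^+}c_\nu(\gamma)\int_{\mathfrak a}e^{\langle\nu,h\rangle}f(h)F(h)\,dh .$$
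For such $F$ we have $F(Z_R)=F(b_1)$, so the integral equals $J_{R(\gamma)}(\nu;F)$. By Proposition 2.2 a), b), the sum over $\nu\in\mathfrak a^+$ is $|W|^{-1}$ times the full sum in (4.3). ∎

We return to Theorem 4.1. The law of $g$ is a countable mixture of compactly supported left $K^0$-invariant laws, so we may assume compact support. Put $X=k_1gk_2$, with independent Haar elements of $K$. Then $H(X)$ has the law of $H(gk)$.

Take for $\chi$ the indicator of $G^1$. By Proposition 2.2 d), formula (4.3) reads
$$\mathbf E\bigl[F(\ell(X));\,X\in G^1\bigr]=\frac1{|\Gamma|}\sum_{\gamma\in\Gamma\cap G^1}J_{R(\gamma)}(\rho;F).$$
The event $X\in G^1$ means $k_2k_1\in K^0$, and its probability is $|\Gamma\cap G^1|/|\Gamma|$. Conditionally on this event, the conjugate $k_2k_1g$ of $X$ has the law of $g$. Theorem 4.1 is proved. ∎

## §5. Comparison of exponents

**5.1. The inequality.**

**Theorem 5.1.** *For every $g\in G$,*
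$$\int_{K^0}\ell(kg)\,dk\ \succeq\ \int_KH(gk)\,dk.\tag{5.1}$$
*Let $\mu$ be any left $K^0$-invariant probability measure with $\int|\varsigma|\,d\mu<\infty$. Then $\int\ell\,d\mu\succeq\Lambda(\mu)$. Moreover, for every convex $W$-invariant function $\Phi:\mathfrak a\to\mathbb R$,*
$$\Phi(\Lambda(\mu))\le\int_G\Phi(\ell(g))\,d\mu(g)\le\int_G\int_K\Phi(H(gk))\,dk\,d\mu(g).\tag{5.2}$$

*Proof.* First suppose that $\mu$ has a compactly supported density on one component of $G$. Then Theorem 4.1 applies; write $Z=Z_{R(\gamma)}$. By (4.2), the path $b$ satisfies the assumptions of Proposition 3.2 for each $\gamma$. Hence
$$\mathbf E[b_1\mid Z,\gamma]=Z,\qquad \mathbf EZ=\mathbf Eb_1=\Lambda(\mu).$$
It follows that
$$\int\ell\,d\mu-\Lambda(\mu)=\mathbf E\,[Z^+-Z]\ \succeq\ 0.\tag{5.3}$$
Jensen's inequality gives $\Phi(\mathbf EZ)\le\mathbf E\Phi(Z)\le\mathbf E\Phi(b_1)$, which is (5.2).

Now fix $g$. Apply these statements to the law of $kg'$, where $k$ is Haar on $K^0$ and $g'$ has a density supported in a shrinking neighborhood of $g$. By continuity of $\ell$, $H$ and $\Phi$, we obtain (5.1), and also (5.2) for the invariant measure on $K^0g$. Finally, integrate over $\mu$, using (1.1) and Jensen's inequality. ∎

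**Corollary 5.2.** *Let $\pi$ be a finite-dimensional algebraic representation of $G$, and let $\mu$ be as in Theorem 5.1. Let $r_1\ge r_2\ge\dots$ be the Lyapunov exponents of $\pi(g_n\cdots g_1)$. Order the eigenvalues $z_i(g)$ of $\pi(g)$ by decreasing modulus. Then, for every $k$,*
$$\int_G\sum_{i\le k}\log|z_i(g)|\,d\mu(g)\ \ge\ r_1+\dots+r_k .$$

*Proof.* In (5.2), take for $\Phi(h)$ the sum of the $k$ largest eigenvalues of $d\pi(h)$. ∎

**Remark.** The constant $1$ cannot be increased. The convolution powers of $\mu$ are again left $K^0$-invariant, and
$$\Lambda(\mu^{*n})=n\Lambda(\mu)\preceq\int\ell\,d\mu^{*n}\preceq\int\varsigma\,d\mu^{*n}=n\Lambda(\mu)+o(n).$$

**5.2. Cases of equality.** Write the difference of the two sides of (5.1) as $\sum_{\alpha\in\Pi}d_\alpha\alpha$, where $d_\alpha\ge0$. For the root systems $C_r$ and $BC_r$ we use the standard coordinates, in which $\mathfrak a^+=\{y_1>\dots>y_r>0\}$. We include $C_1=A_1$ and $C_2=B_2$.

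**Theorem 5.3.** *Let $\mathfrak g$ be simple and $g\in G^0\setminus K$. Then $d_\alpha=0$ if and only if the following three conditions hold:*

i) *$\Sigma$ has type $C_r$ or $BC_r$;*

ii) *the roots $2e_i$ have odd multiplicity;*

iii) *$\alpha$ is the simple root proportional to $e_r$.*

*Thus, under i) and ii),*
$$\int_{K^0}\sum_{i=1}^r\ell_i(kg)\,dk=\int_K\sum_{i=1}^rH_i(gk)\,dk.\tag{5.4}$$

*Proof.* By Kostant's convexity theorem [Ko], the image of the analytic map $k\mapsto H(gk)$ on $K^0$ is the convex hull of $W\varsigma(g)$. This set has interior points, since $W$ acts irreducibly and $\varsigma(g)\ne0$. By Sard's theorem and analyticity, the map is a submersion almost everywhere. Since $K=K^0M$, the variable $H(gk)$ has a density. So Theorem 4.1 and formula (5.3) hold for the invariant measure on $K^0g$.

Suppose that $\alpha^\perp$ is not a wall of $R(\gamma)$ for some $\gamma\in\Gamma\cap G^0$. Then $\mathfrak a^+$ and $s_\alpha\mathfrak a^+$ lie in the same open chamber of $R(\gamma)$. By (1.2), the endpoint $b_1$ lies in $s_\alpha\mathfrak a^+$ with positive probability. Given such an endpoint, the bridge stays in that convex chamber with positive probability. On this event $Z^+-Z$ is a positive multiple of $\alpha$. Hence $d_\alpha>0$.

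So $d_\alpha=0$ implies that $\alpha^\perp$ is a wall of every such $R(\gamma)$. Taking $\gamma=1$, we find a unique positive root $\hat\alpha$ of odd multiplicity proportional to $\alpha$. Taking $\gamma=\gamma_\beta$, we see that $\langle\hat\alpha,\beta^\vee\rangle$ is even for all $\beta\in\Sigma$. In irreducible root systems, the only roots with this property are the roots $\pm2e_i$ of $C_r$ and $BC_r$. This gives i)–iii).

Conversely, assume i) and ii). The group $M\cap G^0$ is generated by $M^0$ and the elements $\gamma_\beta$ [Kn, §VII.5]. All these elements have determinant $1$ on $\mathfrak g_{2e_i}$. The dimension of this space is odd, so $\gamma^{2e_i}=1$ for $\gamma\in\Gamma\cap G^0$. Thus $R=R(\gamma)$ contains every $2e_i$. Being reduced, it contains no $e_i$.

The path $Z_R(t)$ starts at $\rho$, whose coordinates are positive. Suppose that its $i$-th coordinate first vanishes at time $t$, and consider the roots selected before $t$. Their span does not contain $e_i$. Since they are mutually orthogonal, there are two possibilities.

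- None of them involves $e_i$. Then $2e_i$ is orthogonal to all of them and vanishes at $b_t$, so it is selected at time $t$.
- Exactly one involves $e_i$, say $e_i\mp e_j$ up to sign, and no other involves $e_j$. The root $e_i\pm e_j$ belongs to $R$, by reflection in $e_j^\perp$. It is orthogonal to all the selected roots, and its value at $b_t$ is twice the $i$-th coordinate of $Z_R(t)$, that is, zero. So, up to sign, it is selected at time $t$.

In both cases the $i$-th coordinate stays zero after $t$. Hence all coordinates of $Z$ are nonnegative, and $Z^+$ is a permutation of them. Formula (5.3) now gives (5.4). The other simple roots $e_i-e_{i+1}$ have coordinate sum zero, so (5.4) says precisely that $d_\alpha=0$ for the root in iii). ∎

**5.3. Comments.** By the tables of restricted roots, conditions i) and ii) hold exactly for the simple algebras of hermitian type and for
$$\mathfrak{sp}(p,q),\qquad \mathfrak{so}(1,2n),\qquad \mathfrak f_{4(-20)} .$$
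For the pseudo-unitary and real symplectic groups, (5.4) also follows from the formulas of [AB] and [Sa], whose proofs use complex analysis. Theorem 5.3 shows that the identity depends only on the root system and the parity of a multiplicity, and needs no invariant complex structure.

## Addendum. The classical groups

In the standard coordinates, $\gamma=(\gamma_1,\dots,\gamma_r)$ is a collection of signs. The systems $R(\gamma)$ of Theorem 4.1 are as follows, with $p\le q$.

| | $G$ | $R(\gamma)$ |
|---|---|---|
| 1 | complex groups, $\mathrm{GL}(n,\mathbb H)$ | empty |
| 2 | $\mathrm U(p,q)$, $\mathrm{Sp}(p,q)$, $\mathrm{SO}^*(2n)$ | all $\pm2e_i$ |
| 3 | $\mathrm{Sp}(2n,\mathbb R)$ | all $\pm2e_i$, and $\pm e_i\pm e_j$ with $\gamma_i=\gamma_j$ |
| 4 | $\mathrm{SO}(p,q)$, $q-p$ even | $\pm e_i\pm e_j$ with $\gamma_i=\gamma_j$ |
| 5 | $\mathrm{SO}(p,q)$, $q-p$ odd | the roots in line 4, and $\pm e_i$ with $\gamma_i=1$ |
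| 6 | $\mathrm{GL}(n,\mathbb R)$ | $e_i-e_j$ with $\gamma_i=\gamma_j$ |

In lines 4–6, the component containing $\gamma$ is determined by $\prod\gamma_i$.

In line 1, the vector $\ell(g)$ has the law of $H(gk)^+$.

In line 2, the coordinates of the bridge stick to zero independently, given the endpoint $H=H(gk)$. A bridge from $\rho_i>0$ to $H_i$ meets zero with probability $e^{-2\rho_i\max(H_i,0)}$. So $\ell(g)$ is obtained in law by replacing each $H_i$ by zero with this probability and then sorting. For example, under the assumptions of Theorem 4.1, the probability that all eigenvalues of $g\in\mathrm U(p,q)$ lie on the unit circle is
$$\mathbf E\exp\Bigl(-2\sum_{i=1}^p(p+q-2i+1)\max(H_i,0)\Bigr).$$
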